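\documentclass[reqno]{amsart}
\usepackage{a4wide,mathrsfs,mathtools,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ppi}{\boldsymbol\pi}
\newcommand{\GG}{\mathscr G}
\newcommand{\UU}{\mathcal U}
\newcommand{\LIP}{{\rm LIP}}
\newcommand{\Der}{{\rm Der}^{2,2}}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\b}{\boldsymbol b}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Universal infinitesimal Hilbertianity]{A sub-Riemannian characterisation of universal infinitesimal Hilbertianity}
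\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a complete, separable, locally compact metric space is infinitesimally Hilbertian for every measure if and only if a single Borel sub-Riemannian structure computes the length of all its rectifiable curves. Without local compactness, the equivalent condition is that every compact subset carries such a structure. Both statements are sharp: the structure cannot always be chosen continuous, and a global one may fail to exist on a closed subset of $c_0$. As applications, we show that ${\rm RCD}(K,\infty)$ spaces are universally infinitesimally Hilbertian, and that the $2$-Wasserstein space has this property exactly when its base does.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\paragraph{\it General overview}\ \
A complete separable metric space $(\X,\sfd)$ is \emph{universally infinitesimally Hilbertian} (UIH) if $W^{1,2}(\X,\sfd,\mm)$ is a Hilbert space for every Borel measure $\mm$ that is finite on bounded sets. Le Donne, Lu\v ci\'c and Pasqualetto \cite{LLP} proved that complete sub-Riemannian manifolds are UIH. Several other classes of examples are now known, and N\'u\~nez-Zimbr\'on, Pasqualetto and Soultanis \cite{NPS} ask which metric spaces have this property. We show that the theorem of \cite{LLP} holds without any smoothness or dimension assumption, and that in this generality it has a converse:
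\[
\text{A locally compact space is UIH exactly when it is sub-Riemannian in a Borel sense.}
\]
The second condition involves no reference measure and no exceptional family of curves.

\medskip
\paragraph{\it Outline of the paper}\ \
A sub-Riemannian structure on a manifold consists of a Euclidean vector bundle and a morphism $\psi$ from it to the tangent bundle. On a metric space we use as coordinates a sequence $f=(f_k)_k$ of bounded Lipschitz functions, so that the velocity of a curve $\gamma$ is $(f\circ\gamma)'_t\in\R^\N$. We take $\X\times\ell^2$ as the bundle, and let $\psi$ be a Borel family of continuous linear maps $\psi_x\colon\ell^2\to\R^\N$. We call $\X$ \emph{Borel sub-Riemannian} if $f$ and $\psi$ can be chosen so that \emph{every} absolutely continuous curve has metric speed
\begin{equation}\label{eq:intro}
|\dot\gamma_t|=\inf\big\{|u|\;\big|\;u\in\ell^2,\ \psi_{\gamma_t}(u)=(f\circ\gamma)'_t\big\}\quad\text{for a.e. }t.
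\end{equation}

\begin{theorem}[Characterisation]\label{thm:main}
For a complete separable metric space $\X$, the following are equivalent:
\begin{itemize}
\item[\rm i)] $\X$ is universally infinitesimally Hilbertian.
\item[\rm ii)] Every compact subset of $\X$ is Borel sub-Riemannian.
\end{itemize}
They are implied by the next condition, and are equivalent to it when $\X$ is locally compact:
\begin{itemize}
\item[\rm iii)] $\X$ is Borel sub-Riemannian.
\end{itemize}
\end{theorem}

In particular, the distance of a locally compact UIH length space is a Carnot--Carath\'eodory distance. The number of vector fields needed is at most the Hausdorff dimension (Remark \ref{rmk:rank}). One would like i) and iii) to be equivalent on all spaces, and $\psi$ to be continuous. Neither is true, whatever coordinates are used.

\begin{theorem}[Sharpness]\label{thm:sharp}\
\begin{itemize}
\item[\rm a)] There is a compact geodesic UIH space on which \eqref{eq:intro} cannot be achieved with a continuous structure.
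\item[\rm b)] There is a closed subset of $c_0$ that is UIH and not Borel sub-Riemannian. There is also a complete separable length space with these two properties.
\end{itemize}
\end{theorem}

The criterion behind Theorem \ref{thm:main} can be checked in infinite dimensions.

\begin{theorem}[New UIH spaces]\label{thm:new}\
\begin{itemize}
\item[\rm a)] If $(\X,\sfd,\mm)$ is an ${\rm RCD}(K,\infty)$ space with full support, then $(\X,\sfd)$ is UIH.
\item[\rm b)] A complete separable metric space $\X$ is UIH if and only if $(\mathscr P_2(\X),W_2)$ is UIH.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{thm:main} has three ingredients:
\begin{itemize}
\item[1)] Every derivation with divergence is almost everywhere the velocity of a curve. This gives an embedding theorem that needs neither continuity nor convexity of the metric (Theorem \ref{thm:emb}).
\item[2)] Consequently, $\X$ is UIH if and only if, for each measure on curves, some structure satisfies \eqref{eq:intro} along almost every curve (Theorem \ref{thm:plan}).
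\item[3)] On a compact set, a Hahn--Banach argument removes the dependence on the measure. At each point it discards enough velocities for the remaining ones to fit in one ellipsoid, while each curve loses only a null set of times (Section \ref{s:main}).
\end{itemize}
Theorems \ref{thm:new} and \ref{thm:sharp} are proved in Sections \ref{s:new} and \ref{s:sharp}, respectively.

\medskip
\paragraph{\it Comparison with previous works}\ \
Besides sub-Riemannian manifolds \cite{LLP} (see also \cite{LP}), the spaces known to be UIH include:
\begin{itemize}
\item[i)] locally ${\rm CAT}(\kappa)$ spaces \cite{DGPS};
\item[ii)] Wasserstein spaces over Riemannian manifolds and Hilbert spaces \cite{FSS};
\item[iii)] spaces with tangents that split along blow-ups of curves, such as Alexandrov spaces and ${\rm RCD}(K,N)$ spaces with $N<\infty$ \cite{NPS};
\item[iv)] metric surfaces with the Euclidean tangent property (ET) \cite{LS}.
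\end{itemize}
The general criterion iii) is not necessary, as the Heisenberg group shows. Property (ET) characterises UIH among metric surfaces but not in general \cite{LS}. To our knowledge, Theorem \ref{thm:main} is the first geometric characterisation valid for all complete separable spaces. Theorem \ref{thm:new}\,a) settles a question left open in \cite[Section 1]{NPS}. Part b) contains the case of compact Alexandrov bases, which is predicted there.

Several ideas come from earlier work. Deducing Hilbertianity from an embedding of derivations is the strategy of \cite{DGPS,LLP}. We replace the superposition principle for currents used there with that of Ambrosio and Trevisan \cite{AT}; see \cite{ST} for the relations between the two. For a fixed measure, the link between Sobolev gradients and velocities of almost every curve is developed in \cite{Gig18,ES}. Objects adapted to every curve go back to the weak tangent fields of Alberti, Cs\"ornyei and Preiss \cite{ACP}; see also \cite{DES}. Lemma \ref{lem:sep} is a variant, for several families of measures, of Rainwater's lemma \cite{Rai}, which is applied to curves in \cite{Bate,AM}.

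The example in $c_0$ is modelled on Blackwell's theorem that limits in probability cannot be identified by a Borel function \cite{Bla}. Its analysis uses a game of Martin \cite{Martin}, and iterated ultrafilter limits in the spirit of \cite{Kal}. For determinacy as a source of Borel obstructions, compare \cite{Marks}.

\section{Derivations and plans on metric spaces}
Throughout, $(\X,\sfd)$ is complete and separable, and measures on $\X$ are Borel and finite on bounded sets. We use the calculus of Di Marino \cite{DM}, as in \cite[Section 2]{LLP}.

Let $\LIP_{bs}(\X)$ be the space of Lipschitz functions with bounded support, and let ${\rm lip}_a$ denote the asymptotic Lipschitz constant. A \emph{derivation} is a linear map $\b\colon\LIP_{bs}(\X)\to L^0(\mm)$ that satisfies the Leibniz rule and $|\b(g)|\le h\,{\rm lip}_a(g)$ for some $h\in L^0(\mm)$. The least such $h$ is $|\b|={\rm ess\,sup}\{\b(g):{\rm Lip}(g)\le1\}$. By locality, $\b$ extends to all Lipschitz functions. We write $\b\in\Der(\X;\mm)$ if $|\b|\in L^2(\mm)$ and there is ${\rm div}(\b)\in L^2(\mm)$ with $\int\b(g)\,\d\mm=-\int g\,{\rm div}(\b)\,\d\mm$ for all $g\in\LIP_{bs}(\X)$.

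We need three facts about $W^{1,2}=W^{1,2}(\X,\sfd,\mm)$:
\begin{itemize}
\item[(S1)] Every $g\in\LIP_{bs}(\X)$ is in $W^{1,2}$, with $|Dg|\le{\rm Lip}(g)$ and $|\b(g)|\le|Dg||\b|$ for all $\b\in\Der(\X;\mm)$ \cite{DM}.
\item[(S2)] If $W^{1,2}$ is Hilbert, then $|Dg|^2=\Gamma(g,g)$ for a symmetric bilinear map $\Gamma$ with values in $L^1(\mm)$ \cite[Proposition 2.3.17]{Gig18}.
\item[(S3)] If $|\b+\b'|^2+|\b-\b'|^2=2|\b|^2+2|\b'|^2$ a.e.\ for all $\b,\b'\in\Der(\X;\mm)$, then $W^{1,2}$ is Hilbert \cite[Proposition 2.7]{LLP}.
\end{itemize}

Fix a sequence $\varphi=(\varphi_k)_k$ of $1$-Lipschitz functions in $\LIP_{bs}(\X)$ such that
\begin{equation}\label{eq:norming}
\sup_k|\varphi_k(x)-\varphi_k(y)|=\sfd(x,y)\wedge1\quad\text{for all }x,y\in\X.
\end{equation}
One choice is $\varphi_k=(1-\sfd(\cdot,x_k))^+$ with $(x_k)_k$ dense. The restriction of $\varphi$ to a closed subset has the same properties. By \eqref{eq:norming}, every absolutely continuous curve satisfies
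\begin{equation}\label{eq:speed}
|\dot\gamma_t|=\|(\varphi\circ\gamma)'_t\|_\infty\quad\text{for a.e. }t.
\end{equation}

A \emph{plan} is a finite Borel measure $\ppi$ on $C([0,1],\X)$ concentrated on the set $AC^2$ of absolutely continuous curves with square-integrable speed. We set $\hat\ppi\coloneqq\ppi\otimes\mathcal L^1|_{[0,1]}$ and $\e(\gamma,t)\coloneqq\gamma_t$.

\begin{remark}\label{rmk:weak}
When only the null sets of $\ppi$ matter, we may reweight it so that $|\dot\gamma_t|\in L^1(\hat\ppi)$. Suppose then that equi-Lipschitz functions $g_n$ converge pointwise to $g$. The derivatives $(g_n\circ\gamma)'$ are dominated by a multiple of $|\dot\gamma|$ and converge weakly along each curve. Hence they converge to $(g\circ\gamma)'$ weakly in $L^1(\hat\ppi)$. Also, if $\theta_n\to\theta$ weakly$^*$ in $L^\infty(\e_*\hat\ppi)$, then $\theta_n\circ\e\to\theta\circ\e$ weakly$^*$ in $L^\infty(\hat\ppi)$.
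\end{remark}

We give $\R^\N$ the product topology. The following is \cite[Theorem 7.1]{AT}.

\begin{theorem}[Superposition principle]\label{thm:AT}
Let $(\nu_t)_{t\in[0,1]}$ be a weakly continuous curve of probability measures on $\R^\N$. Let $c\colon[0,1]\times\R^\N\to\R^\N$ be Borel, with each component in $L^1(\nu_t\,\d t)$. Suppose that
\[
\frac{\d}{\d t}\int p\,\d\nu_t=\int\nabla p\cdot c_t\,\d\nu_t
\]
in the sense of distributions, for every smooth function $p$ of finitely many coordinates that is bounded with bounded gradient. Then there is a probability measure on $C([0,1],\R^\N)$ with time marginals $\nu_t$, concentrated on coordinatewise absolutely continuous solutions of $y'_t=c_t(y_t)$.
\end{theorem}

\begin{lemma}\label{lem:lift}
Let $f$ be a sequence of bounded Lipschitz functions that contains all the $\varphi_k$. Let $y\colon[0,1]\to\R^\N$ be coordinatewise absolutely continuous, with $y_t\in f(\X)$ for a.e.\ $t$. Suppose that the derivatives of its $\varphi$-coordinates are bounded by $h\in L^2(0,1)$. Then $y=f\circ\gamma$ for a unique $\gamma\in AC^2$. Moreover, $|\dot\gamma|\le h$, and $\gamma$ is a Borel function of $y$.
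\end{lemma}
\begin{proof}
Define $\gamma_t\coloneqq f^{-1}(y_t)$ for a.e.\ $t$. By \eqref{eq:norming} and subdivision, $\sfd(\gamma_s,\gamma_t)\le\int_s^th$. By completeness, $\gamma$ extends to $[0,1]$ with the same bound, and $f\circ\gamma=y$ by continuity. The map $\gamma\mapsto f\circ\gamma$ is a continuous injection between Polish spaces, so its inverse is Borel.
\end{proof}

\begin{proposition}[Derivations are velocities]\label{prop:vel}
Let $\b\in\Der(\X;\mm)$ and let $f$ be a sequence of bounded Lipschitz functions. There is a plan $\ppi$ with the following property. If a Borel set $S\subseteq\X\times\R^\N$ contains $(\gamma_t,(f\circ\gamma)'_t)$ for $\hat\ppi$-a.e.\ $(\gamma,t)$, then it contains $(x,\b(f)(x))$ for $\mm$-a.e.\ $x$.
\end{proposition}
\begin{proof}
We may enlarge $f$ so that it contains $\varphi$. Countably many plans can be added with positive weights, so it suffices to obtain the conclusion on one ball $B$ of positive measure. Take $\eta\in\LIP_{bs}(\X)$ with $0\le\eta\le1$ and $\eta=1$ on $B$. Set
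\[
\mu\coloneqq\mm|_{{\rm spt}\,\eta},\qquad w\coloneqq\eta\,\b(f),\qquad\sigma\coloneqq\eta\,{\rm div}(\b)+\b(\eta).
\]
Testing the divergence with $\eta\,p(f)$ gives
\begin{equation}\label{eq:div}
\int\nabla p(f)\cdot w\,\d\mu=-\int p(f)\,\sigma\,\d\mu
\end{equation}
for polynomials $p$. By $C^1$ approximation, the same holds for smooth functions of finitely many coordinates. In particular $\int\sigma^+\d\mu=\int\sigma^-\d\mu$.

On $\R\times\R^\N$, with variables $(z,y)$, consider the measures
\[
\nu_t\coloneqq\delta_0\otimes f_*\mu+\mathcal L^1|_{(t-1,0)}\otimes f_*(\sigma^+\mu)+\mathcal L^1|_{(0,t)}\otimes f_*(\sigma^-\mu),
\]
whose total mass does not depend on $t$. Let $c\coloneqq(1,0)$ on $\{z\ne0\}$, let $c(0,f(x))\coloneqq(0,w(x))$, and let $c\coloneqq0$ elsewhere. By \eqref{eq:div},
\[
\int\nabla p\cdot c\,\d\nu_t=\int p(t,f)\,\sigma^-\d\mu-\int p(t-1,f)\,\sigma^+\d\mu=\frac{\d}{\d t}\int p\,\d\nu_t.
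\]
After normalising and scaling back, Theorem \ref{thm:AT} gives a finite measure $\lambda$ on integral curves $(z_t,y_t)$ of $c$, with marginals $\nu_t$.

Since $|\b(\varphi_k)|\le|\b|\in L^2(\mu)$, Lemma \ref{lem:lift} shows that $y=f\circ\gamma$ with $\gamma\in AC^2$ for $\lambda$-a.e.\ curve. Let $\ppi$ be the law of $\gamma$. Almost everywhere on $\{z_t=0\}$ we have $(f\circ\gamma)'_t=w(\gamma_t)$. The restriction of $\lambda\otimes\mathcal L^1$ to this set is mapped to $\mu$ by $\gamma_t$. Hence $(x,w(x))\in S$ for $\mu$-a.e.\ $x$, and $w=\b(f)$ on $B$.
\end{proof}

\section{Borel sub-Riemannian structures}
\subsection{Definitions and first properties}
It is convenient to describe a structure by the scalar products of the differentials of the coordinates. A \emph{cometric} is a real symmetric matrix $G=(G_{jk})_{j,k\in\N}$ such that $G[\xi]\coloneqq\sum G_{jk}\xi_j\xi_k\ge0$ for every finitely supported $\xi$. For $v\in\R^\N$ we define $\|v\|_G\in[0,+\infty]$ by
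\begin{equation}\label{eq:dual}
\|v\|_G^2\coloneqq\sup_\xi\big(2\,\xi\cdot v-G[\xi]\big).
\end{equation}
Rational $\xi$ suffice here, and $\|v\|_G$ is lower semicontinuous in $(G,v)$. It is the least $\lambda$ such that $|\xi\cdot v|\le\lambda\,G[\xi]^{1/2}$ for all $\xi$. Being dual to a Hilbert seminorm, it is a Hilbert norm on the vector space where it is finite.

\begin{definition}\label{def:str}
A \emph{Borel sub-Riemannian structure} on $\X$ is a pair $(f,G)$, where $f$ is a sequence of bounded Lipschitz functions and $G$ is a Borel map from $\X$ to the cometrics. It is \emph{continuous} if each $G_{jk}$ is. It \emph{computes} an absolutely continuous curve $\gamma$ if
\[
\|(f\circ\gamma)'_t\|_{G(\gamma_t)}=|\dot\gamma_t|\quad\text{for a.e. }t.
\]
The space $\X$ is \emph{Borel sub-Riemannian} if some structure computes all absolutely continuous curves.
\end{definition}

By reparametrisation and subdivision, it is enough to compute the $1$-Lipschitz curves on $[0,1]$. The Cholesky factorisation gives Borel maps $a_k\colon\X\to\ell^2$ with $\langle a_j,a_k\rangle=G_{jk}$. If $\psi_x(u)\coloneqq(\langle a_k(x),u\rangle)_k$, then $\|v\|_{G(x)}=\inf\{|u|:\psi_x(u)=v\}$ by the Riesz theorem. Conversely, any $\psi$ defines vectors $a_k$ and hence a cometric. So Definition \ref{def:str} agrees with \eqref{eq:intro}.

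Let $\GG$ be the set of cometrics with $G_{kk}\le1$ for all $k$. It is compact and metrisable in the product topology. For $G\in\GG$ we have $\|v\|_G\ge\|v\|_\infty$. Hence, by \eqref{eq:speed}, for $G\colon\X\to\GG$,
\begin{equation}\label{eq:onesided}
(\varphi,G)\text{ computes }\gamma\quad\Longleftrightarrow\quad\|(\varphi\circ\gamma)'_t\|_{G(\gamma_t)}\le|\dot\gamma_t|\text{ for a.e. }t.
\end{equation}

\begin{remark}
On a complete sub-Riemannian manifold, take $f_k\in C_c^\infty$ whose differentials span every cotangent space, and let $G_{jk}$ be the scalar products of their horizontal gradients. This structure computes every curve by \cite[Proposition 4.5]{LLP}.

For Borel data, it would not be enough to ask that the structure induce the distance. Consider the metric on $\R^2$ equal to $|v|$ on the rational lines parallel to the axes and to $2|v|$ elsewhere. It induces the $\ell^1$ distance, which is not UIH.
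\end{remark}

\subsection{The embedding theorem and a criterion along plans}
The next result extends \cite[Theorem 1.1]{LLP}, where $\rho$ is a sub-Finsler metric.

\begin{theorem}[Embedding theorem]\label{thm:emb}
Let $f$ be a sequence of bounded Lipschitz functions and let $\b\in\Der(\X;\mm)$. There is a plan $\ppi_{\b}$ such that, for every Borel function $\rho\colon\X\times\R^\N\to[0,+\infty]$,
\[
\rho\big(\gamma_t,(f\circ\gamma)'_t\big)=|\dot\gamma_t|\quad\hat\ppi_{\b}\text{-a.e.}\qquad\Longrightarrow\qquad\rho\big(x,\b(f)(x)\big)=|\b|(x)\quad\mm\text{-a.e.}
\]
In particular, if $\rho$ gives the speed of every curve, then the linear map $\b\mapsto\b(f)$ preserves pointwise norms.
\end{theorem}
\begin{proof}
Choose a sequence $g$ of $1$-Lipschitz functions in $\LIP_{bs}(\X)$ that contains $\varphi$ and satisfies $|\b|=\|\b(g)\|_\infty$ a.e. By \eqref{eq:speed}, $|\dot\gamma_t|=\|(g\circ\gamma)'_t\|_\infty$ a.e.\ along every curve. Apply Proposition \ref{prop:vel} to the sequence $(f,g)$ and the set $S\coloneqq\{(x,v,v'):\rho(x,v)=\|v'\|_\infty\}$.
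\end{proof}

\begin{theorem}\label{thm:plan}
The following are equivalent:
\begin{itemize}
\item[\rm a)] $\X$ is UIH.
\item[\rm b)] For every plan $\ppi$ there is a Borel map $G\colon\X\to\GG$ such that $(\varphi,G)$ computes $\ppi$-a.e.\ curve.
\item[\rm c)] There is a sequence $f$ such that, for every plan $\ppi$, some structure $(f,G)$ computes $\ppi$-a.e.\ curve.
\end{itemize}
In particular, closed subsets of UIH spaces are UIH.
\end{theorem}
\begin{proof}
${\rm a)}\Rightarrow{\rm b)}$ Assume $|\dot\gamma_t|\in L^1(\hat\ppi)$ and set $\mm\coloneqq\e_*((1+|\dot\gamma_t|)\hat\ppi)$. Take a Borel function $h$ of the curve and $\zeta\in C^1_c(0,1)$, both with values in $[0,1]$. As in \cite{DM}, the formula
\[
\b(g)\,\mm\coloneqq\e_*\big(h(\gamma)\zeta(t)(g\circ\gamma)'_t\,\hat\ppi\big)
\]
defines a derivation. It satisfies $|\b|\mm\le\e_*(h\zeta|\dot\gamma_t|\hat\ppi)\le\mm$ and ${\rm div}(\b)\mm=\e_*(h\zeta'\hat\ppi)$, so $\b\in\Der(\X;\mm)$. By (S1),
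\[
\bigg|\int h\zeta\,(g\circ\gamma)'_t\,\d\hat\ppi\bigg|\le\int|Dg||\b|\,\d\mm\le\int h\zeta\,|Dg|(\gamma_t)\,|\dot\gamma_t|\,\d\hat\ppi.
\]
Since $h$ and $\zeta$ are arbitrary, $|(g\circ\gamma)'_t|\le|Dg|(\gamma_t)|\dot\gamma_t|$ holds $\hat\ppi$-a.e. By (S1) and (S2), $G_{jk}\coloneqq\Gamma(\varphi_j,\varphi_k)$ has a Borel representative with values in $\GG$. Taking $g=\xi\cdot\varphi$ with $\xi$ rational gives the inequality in \eqref{eq:onesided}.

${\rm b)}\Rightarrow{\rm c)}$ Take $f=\varphi$.

${\rm c)}\Rightarrow{\rm a)}$ Fix $\mm$ and $\b,\b'\in\Der(\X;\mm)$. Choose $G$ for the plan $\ppi_{\b}+\ppi_{\b'}+\ppi_{\b+\b'}+\ppi_{\b-\b'}$. By Theorem \ref{thm:emb}, $|\boldsymbol c|=\|\boldsymbol c(f)\|_G$ a.e.\ for each of these four derivations $\boldsymbol c$. The parallelogram rule for $\|\cdot\|_G$ and (S3) give a).
\end{proof}

\section{Main result: one structure for all curves}\label{s:main}
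\subsection{Separation of families of measures}
Call a set $A$ of non-negative measures \emph{hereditary} if $0\le a'\le a\in A$ implies $a'\in A$.

\begin{lemma}\label{lem:sep}
Let $A_1,\dots,A_n$ be convex, weakly$^*$ compact, hereditary sets of finite non-negative measures on a compact metric space $K$. Suppose that $\bigcap_iA_i=\{0\}$. Then there is a Borel cover $K=N_1\cup\dots\cup N_n$ such that $a(N_i)=0$ for all $i$ and all $a\in A_i$.
\end{lemma}
\begin{proof}
Let $M_+$ be the cone of finite non-negative measures on $K$, and fix $\eps>0$. The set $C\coloneqq\prod_i(A_i-M_+)$ is convex and weakly$^*$ closed. By heredity, it is disjoint from the compact convex set $\{(\eps p,\dots,\eps p):p\in\mathscr P(K)\}$. The Hahn--Banach theorem gives $g_1,\dots,g_n\in C(K)$ with
\[
\sup_{(a_i)\in C}\sum_i\int g_i\,\d a_i<\eps\min_K\sum_ig_i.
\]
Finiteness of the supremum forces $g_i\ge0$. As $0\in C$, the minimum is positive, and we normalise it to be $1$. The sets $E_i^\eps\coloneqq\{g_i\ge1/n\}$ then cover $K$, and $a(E_i^\eps)\le n\eps$ for $a\in A_i$.

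Put $N_i\coloneqq\limsup_jE_i^{2^{-j}}$. These sets cover $K$ by the pigeonhole principle, and they are null as required by the Borel--Cantelli lemma.
\end{proof}

\subsection{Construction of the structure}
We shall use that a Borel subset of a product of Polish spaces with non-empty compact sections contains the graph of a Borel map \cite[Theorem 18.18]{Kec}.

\begin{proposition}\label{prop:cpt}
Let $\X$ be UIH and let $K\subseteq\X$ be compact. There is a Borel map $G\colon K\to\GG$ such that $(\varphi,G)$ computes every absolutely continuous curve in $K$.
\end{proposition}
\begin{proof}
Let $\mathscr C$ be the compact space of $1$-Lipschitz curves $[0,1]\to K$. Let $Q\coloneqq[-1,1]^\N$, and for $G\in\GG$ let $\mathcal E(G)\coloneqq\{v:\|v\|_G\le1\}\subseteq Q$. By \eqref{eq:onesided} and arclength reparametrisation, it suffices to arrange that
\begin{equation}\label{eq:goal}
(\varphi\circ\gamma)'_t\in\mathcal E(G(\gamma_t))\quad\text{for every }\gamma\in\mathscr C\text{ and a.e. }t.
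\end{equation}

\textsc{Step 1: compact families of measures.} Fix a countable family $\mathscr B$ of closed subsets of $Q$ that contains a neighbourhood base at each point. Let $I$ be the set of pairs $\iota=(B,r)$ with $B\in\mathscr B$ and $r\in\mathbb Q\cap(0,1)$. Define
\begin{align*}
\GG_\iota&\coloneqq\{G\in\GG:\mathcal E(G)\cap B\ne\emptyset\},\\
D_\iota&\coloneqq\big\{(\gamma,t)\in\mathscr C\times[0,1-r]:h^{-1}(\varphi(\gamma_{t+h})-\varphi(\gamma_t))\in B\text{ for all }h\in(0,r]\big\},\\
A_\iota&\coloneqq\big\{\e_*\theta:\theta\text{ is concentrated on }D_\iota\text{ and }0\le\theta\le\hat\ppi\text{ for some }\ppi\in\mathscr P(\mathscr C)\big\}.
\end{align*}
The set $\GG_\iota$ is compact, because $\{(G,v):v\in\mathcal E(G)\}$ is compact. The set $D_\iota$ is compact too, so the admissible pairs $(\theta,\ppi)$ form a weakly$^*$ compact convex set. Hence $A_\iota$ is compact and convex. It is hereditary, since $\theta$ can be multiplied by $g\circ\e$ for any Borel function $0\le g\le1$.

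\textsc{Step 2: incompatible velocities.} Call a finite set $J\subseteq I$ \emph{forbidden} if $\bigcap_{\iota\in J}\GG_\iota=\emptyset$. We claim that in this case $\bigcap_{\iota\in J}A_\iota=\{0\}$.

Suppose that $a=\e_*\theta_\iota$ for each $\iota\in J$, with $\theta_\iota\le\hat\ppi_\iota$ as above. Apply Theorem \ref{thm:plan}\,b) to $\sum_{\iota\in J}\ppi_\iota$, obtaining a map $G'$. For $\theta_\iota$-a.e.\ $(\gamma,t)$, the vector $(\varphi\circ\gamma)'_t$ belongs both to $\mathcal E(G'(\gamma_t))$ and to the set $B$ of the pair $\iota$. Thus $G'(x)\in\bigcap_{\iota\in J}\GG_\iota$ for $a$-a.e.\ $x$, which forces $a=0$.

\textsc{Step 3: selection.} For each forbidden $J$, Lemma \ref{lem:sep} gives a Borel cover $(N_{J,\iota})_{\iota\in J}$ of $K$. The countable union $N_\iota\coloneqq\bigcup_{J\ni\iota}N_{J,\iota}$ is null for every measure in $A_\iota$. For each $x\in K$, the set $\{\iota:x\notin N_\iota\}$ has no forbidden subset. By compactness,
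\[
\mathscr K(x)\coloneqq\{G\in\GG:G\in\GG_\iota\text{ whenever }x\notin N_\iota\}
\]
is non-empty and compact. The graph of $\mathscr K$ is Borel, so there is a Borel selection $G(x)\in\mathscr K(x)$.

\textsc{Step 4: verification.} Fix $\gamma\in\mathscr C$, and take $\ppi=\delta_\gamma$ in the definition of $A_\iota$. We find that, for a.e.\ $t$ and all $\iota$, $(\gamma,t)\in D_\iota$ implies $\gamma_t\notin N_\iota$. Fix such a $t<1$ at which $v\coloneqq(\varphi\circ\gamma)'_t$ exists. If $B\in\mathscr B$ is a neighbourhood of $v$, then $(\gamma,t)\in D_{(B,r)}$ for small $r$. Hence $\mathcal E(G(\gamma_t))$ meets $B$. Since $\mathcal E(G(\gamma_t))$ is closed, it contains $v$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:plan} gives ${\rm iii)}\Rightarrow{\rm i)}$, and Proposition \ref{prop:cpt} gives ${\rm i)}\Rightarrow{\rm ii)}$.

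For the other implications we pass to a limit. Given Borel maps $G_n\colon\X\to\GG$, the selection theorem provides a Borel map $G$ such that $G(x)$ is a cluster point of $(G_n(x))_n$ for every $x$. By \eqref{eq:onesided} and lower semicontinuity, $(\varphi,G)$ computes each curve that is computed by $(\varphi,G_n)$ for all large $n$.

Assume ii) and let $\ppi$ be a plan. It is concentrated on an increasing union of compact sets $\mathscr C_n$ of curves. The compact sets $K_n\coloneqq\e(\mathscr C_n\times[0,1])$ are Borel sub-Riemannian, hence UIH. Theorem \ref{thm:plan}\,b), applied on $K_n$ to $\ppi|_{\mathscr C_n}$, gives a map $G_n$, which we extend by $0$. The resulting structure $(\varphi,G)$ computes $\ppi$-a.e.\ curve, so i) holds.

Finally, let $\X$ be UIH and locally compact. Choose increasing compact sets $K_n$ whose interiors cover $\X$, and let $G_n$ be given by Proposition \ref{prop:cpt} and extended by $0$. Every curve lies in $K_n$ for large $n$, so iii) holds.
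\end{proof}

\begin{remark}\label{rmk:rank}
Let $\X$ be locally compact and UIH, and let $(\varphi,G)$ be the structure just built. By \eqref{eq:norming}, a curve with absolutely continuous coordinates and $\int\|(\varphi\circ\gamma)'\|_{G(\gamma)}\,\d t<\infty$ is absolutely continuous in $\X$. So the Carnot--Carath\'eodory distance of $(\varphi,G)$ is the length distance of $\X$.

By \cite[Proposition 4.13]{ES}, the matrices $\Gamma(\varphi_j,\varphi_k)$ in the proof of Theorem \ref{thm:plan} have rank at most $\dim_H\X$ a.e. A bound on the rank defines a compact subset of $\GG$, which can replace $\GG$ throughout this section. Hence $G$ can be chosen of rank at most $\dim_H\X$ everywhere.
\end{remark}

\section{Applications in infinite dimensions}\label{s:new}
\subsection{Spaces with Ricci curvature bounded below}
Let $(\X,\sfd,\mm)$ be ${\rm RCD}(K,\infty)$ with full support. We use the following facts from \cite{AGS,AGMR}. For $s>0$ the heat flow is given at every point by probability kernels, $H_sg(x)=\int g\,\d h_{s,x}$, with $h_{s,x}\ll\mm$ depending measurably on $x$. For $g\in\LIP_{bs}(\X)$, the function $H_sg$ is $e^{-Ks}{\rm Lip}(g)$-Lipschitz and tends to $g$ pointwise as $s\to0$. Its local Lipschitz constant satisfies
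\begin{equation}\label{eq:BE}
{\rm lip}(H_sg)^2\le e^{-2Ks}H_s(|Dg|^2)\quad\text{at every point of }\X.
\end{equation}
A related use of heat flow regularisation appears in \cite{GH}.

\begin{proof}[Proof of Theorem \ref{thm:new}\,{\rm a)}]
The formula $(G_n)_{jk}\coloneqq H_{1/n}\Gamma(\varphi_j,\varphi_k)$, with $\Gamma$ taken with respect to $\mm$, defines Borel maps $G_n\colon\X\to\GG$ at every point. Fix a plan with $|\dot\gamma_t|\in L^1(\hat\ppi)$. Along a subsequence, the entries of $G_n$ converge weakly$^*$ in $L^\infty(\e_*\hat\ppi)$ to those of a Borel map $G\colon\X\to\GG$. For $g=\xi\cdot\varphi$, the estimate \eqref{eq:BE} gives
\[
2e^{K/n}(H_{1/n}g\circ\gamma)'_t\le2\,G_n(\gamma_t)[\xi]^{1/2}|\dot\gamma_t|\le\big(1+G_n(\gamma_t)[\xi]\big)|\dot\gamma_t|\quad\hat\ppi\text{-a.e.}
\]
By Remark \ref{rmk:weak} we can pass to the weak limit, obtaining $2\,\xi\cdot(\varphi\circ\gamma)'_t\le(1+G(\gamma_t)[\xi])|\dot\gamma_t|$ for all rational $\xi$. By \eqref{eq:dual} and \eqref{eq:onesided}, $(\varphi,G)$ computes $\ppi$-a.e.\ curve. Theorem \ref{thm:plan} concludes the proof.
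\end{proof}

\subsection{Wasserstein spaces}
Let $\nu=(\nu_t)$ be an $AC^2$ curve in $\mathscr P_2(\X)$, and write ${\rm Kin}$ for the integral of the squared speed of a curve. Lisini's theorem \cite{Lis} states that
\begin{equation}\label{eq:Lis}
{\rm Kin}(\nu)=\min\Big\{\int{\rm Kin}\,\d\eta\;\Big|\;\eta\text{ is a plan on }\X\text{ with time marginals }\nu_t\Big\},
\end{equation}
and that minimisers satisfy $|\dot\nu_t|^2=\int|\dot\gamma_t|^2\,\d\eta$ for a.e.\ $t$. As in \cite{FSS}, our coordinates will be integrals of functions on the base.

\begin{proof}[Proof of Theorem \ref{thm:new}\,{\rm b)}]
The Dirac masses form a closed isometric copy of $\X$ in $\mathscr P_2(\X)$, which gives one implication. Conversely, let $\X$ be UIH. For a polynomial $p$ on $\R^\N$, the function $\Phi_p(\mu)\coloneqq\int p(\varphi)\,\d\mu$ is bounded and Lipschitz on $\mathscr P_2(\X)$. Let $\Phi$ be the sequence of those $\Phi_p$ with $p$ a monomial. We verify Theorem \ref{thm:plan}\,c) for $\Phi$.

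\textsc{The structure.} Let $\Pi$ be a plan on $\mathscr P_2(\X)$. The pairs $(\nu,\eta)$ with $\eta$ optimal in \eqref{eq:Lis} form a Borel set. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec} gives a $\Pi$-measurable selection $\eta_\nu$. Apply Theorem \ref{thm:plan}\,b) to the plan $\int\eta_\nu\,\d\Pi(\nu)$, and write the resulting cometric as $G_{jk}=\langle a_j,a_k\rangle$, with $|a_k|\le1$. Identifying polynomials with their sequences of coefficients, define
\[
\nabla_{\rm H}p\coloneqq\sum_k\partial_kp(\varphi)\,a_k,\qquad\mathbf G(\mu)[p]\coloneqq\int|\nabla_{\rm H}p|^2\,\d\mu.
\]
For $\Pi$-a.e.\ $\nu$, the structure $(\varphi,G)$ computes $\eta_\nu$-a.e.\ curve. Fix such a $\nu$ and set $R_t\coloneqq\|(\Phi\circ\nu)'_t\|_{\mathbf G(\nu_t)}$. We must show that $R_t=|\dot\nu_t|$ a.e.

\textsc{Upper bound.} For every $p$ and a.e.\ $t$,
\[
|(\Phi_p\circ\nu)'_t|\le\int|\nabla_{\rm H}p|(\gamma_t)\,|\dot\gamma_t|\,\d\eta_\nu\le\mathbf G(\nu_t)[p]^{1/2}\,|\dot\nu_t|.
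\]
Hence $R_t\le|\dot\nu_t|$ a.e.

\textsc{Lower bound.} In $L^2(\nu_t\,\d t;\ell^2)$, consider the finite sums $U=\sum_j\zeta_j(t)\nabla_{\rm H}p_j$ with $\zeta_j$ bounded and Borel. By the definition of $R$,
\[
\bigg|\int_0^1\sum_j\zeta_j(t)(\Phi_{p_j}\circ\nu)'_t\,\d t\bigg|\le\|R\|_{L^2}\|U\|.
\]
The Riesz theorem gives $u$ with $\|u\|\le\|R\|_{L^2}$ and $(\Phi_p\circ\nu)'_t=\int\langle\nabla_{\rm H}p,u_t\rangle\,\d\nu_t$ for every $p$ and a.e.\ $t$.

By polynomial approximation, $\varphi_*\nu_t$ satisfies the hypotheses of Theorem \ref{thm:AT} with $c_t(\varphi(x))\coloneqq(\langle a_k(x),u_t(x)\rangle)_k$. Moreover $\|c_t\circ\varphi\|_\infty\le|u_t|$. That theorem and Lemma \ref{lem:lift} yield a plan $\tilde\eta$ with marginals $\nu_t$ and $\int{\rm Kin}\,\d\tilde\eta\le\|u\|^2$. By \eqref{eq:Lis}, $\int|\dot\nu_t|^2\,\d t\le\int R_t^2\,\d t$. Together with the upper bound, this gives $R_t=|\dot\nu_t|$ a.e.
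\end{proof}

\section{Sharpness of the characterisation}\label{s:sharp}
In this section $Y\coloneqq[0,1]^2$, with variable $z=(z_1,z_2)$.

\subsection{Failure of continuity}
\begin{proof}[Proof of Theorem \ref{thm:sharp}\,{\rm a)}]
Give $Y$ the Euclidean distance. In each dyadic subsquare, of side $h$, choose an equilateral triangle of side $h/2$. Attach to its vertices the three ends of a tripod with legs of length $h/4$. The resulting space $\X$ is compact and geodesic, and it contains $Y$ isometrically.

As coordinates $f$ take $z_1,z_2$, extended affinely along the legs by sending each centre to the barycentre of its triangle. For each tripod, add the function equal to ${\rm dist}(\cdot,Y)$ on it and to $0$ elsewhere. On $Y$ let $G[\xi]\coloneqq\xi_1^2+\xi_2^2$. On open legs let $G\coloneqq f'\otimes f'$, where $f'\ne0$ is the arclength derivative. At the centres let $G\coloneqq0$. This structure computes every curve, as one sees at density points of the set of times spent in each piece. Thus $\X$ is UIH.

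Suppose now that some continuous structure $(f,G)$ computes every curve. By the theorems of Rademacher and Fubini, there is an interior point $z$ of $Y$ at which all $f_k|_Y$ are differentiable and $\|\d_zf(v)\|_{G(z)}=|v|$ for $v=e_1,e_2,e_1+e_2$. So $\d_zf(e_1)$ and $\d_zf(e_2)$ are orthonormal.

Approximate their Riesz representatives by finitely supported $\xi^1,\xi^2$, and let $P\coloneqq(\xi^1\cdot f,\xi^2\cdot f)$. Then both $\d_z(P|_Y)$ and the Gram matrix of $\xi^1,\xi^2$ for $G(z)$ are as close to the identity as we wish. Given $\eps>0$, continuity of $G$ thus lets us assume $|(P\circ\gamma)'|\le(1+\eps)|\dot\gamma|$ for all curves near $z$.

Consider the tripod of a small dyadic square containing $z$. The images of its ends lie within $\eps h$ of the vertices of an equilateral triangle of side $h/2$. They also lie within $(1+\eps)h/4$ of the image of its centre. For small $\eps$ this is impossible, since the circumradius is $h/(2\sqrt3)>h/4$.
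\end{proof}

\subsection{A closed subset of \texorpdfstring{$c_0$}{c0}}
Consider the four directions and linear forms
\begin{gather*}
v_1=(1,0),\qquad v_2=(0,1),\qquad v_3=(1,1),\qquad v_4=(1,-1),\\
\ell_1=\frac{z_2}2,\qquad\ell_2=\frac{z_1}2,\qquad\ell_3=\frac{z_1-z_2}2,\qquad\ell_4=\frac{z_1+z_2}2.
\end{gather*}
For $a=1,\dots,4$ we have $\ell_a(v_a)=0$, $|\ell_a(z)|\le\|z\|_\infty$ and $\ell_a(2,1)\ge1/2$. Define
\begin{align*}
\mathcal A_j&\coloneqq\big\{(z,u)\in\R^2\times\R:u-\ell_a(z)\in2^{-j}\Z\text{ for some }a\big\},\\
Z&\coloneqq\big\{(z,u)\in Y\times c_0:(z,u_n)\in\mathcal A_{n+3}\text{ for every }n\ge1\big\}.
\end{align*}
The set $Z$ is closed in $\R^2\times c_0\cong c_0$, which carries the supremum norm.

\begin{proposition}\label{prop:Z}
The space $Z$ is UIH.
\end{proposition}
\begin{proof}
For $x=(z,u)\in Z$, let $L_n(x)$ be the first form $\ell_a$ with $u_n-\ell_a(z)\in2^{-n-3}\Z$. Along an absolutely continuous curve $\gamma=(z,u)$ we have $u_n'=L_n(\gamma)(z')$ a.e. In particular $|\dot\gamma|=\|z'\|_\infty$.

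Fix a plan with $|\dot\gamma_t|\in L^1(\hat\ppi)$. Let $L$ be a weak$^*$ limit of a subsequence of $(L_n)$ in $L^\infty(\e_*\hat\ppi)$. We may assume $L(x)(2,1)\ge1/2$ everywhere, so $L(x)\ne0$. Since $u_n\to0$ pointwise on $Z$, Remark \ref{rmk:weak} gives $L(\gamma_t)(z'_t)=0$ for $\hat\ppi$-a.e.\ $(\gamma,t)$.

Choose a Borel generator $\tau(x)$ of $\ker L(x)$ with $\|\tau(x)\|_\infty=1$. In the coordinates $(z_1,z_2,0,\dots)$, the cometric $\tau\otimes\tau$ computes $\ppi$-a.e.\ curve. Now apply Theorem \ref{thm:plan}.
\end{proof}

To rule out a global structure, we construct curves in $Z$ above each of the directions $v_a$, and show that no Borel set can tell the four families apart.

Let $\mathcal R$ be the space of strictly increasing sequences of positive integers. Let $w\in c_0$, and let $m$ be either in $\mathcal R$ or a finite non-decreasing sequence of positive integers; put $m_0\coloneqq0$. The \emph{stretched sequence} $w^m\in c_0$ has $n$-th entry $w_i$ if $m_{i-1}<n\le m_i$, and $0$ if $n$ exceeds all the $m_i$.

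\begin{lemma}\label{lem:curves}
There are Borel maps $\lambda,w^1,\dots,w^4\colon Y\to c_0$ with these properties:
\begin{itemize}
\item[\rm i)] $\lambda(z)$ is strictly decreasing, and $x(z,r)\coloneqq(z,\lambda(z)^r)\in Z$ for all $r\in\mathcal R$.
\item[\rm ii)] $w^a(z)$ is non-increasing and has the same set of values as $\lambda(z)$.
\item[\rm iii)] $w^a$ is $1$-Lipschitz on each segment parallel to $v_a$.
\item[\rm iv)] Each function $i_k^a(z)\coloneqq\#\{i:w_i^a(z)\ge\lambda_k(z)\}$ is bounded, and is locally constant on an open set of full measure.
\end{itemize}
\end{lemma}
\begin{proof}
\textsc{Step 1: a Whitney-type skeleton.} A \emph{cell} of $\mathcal A_j$ is the closure of a component of its complement. Since $u=(u-\ell_1)+(u-\ell_3)-(u-\ell_2)$, the height $u$ oscillates by at most $3\cdot2^{-j}$ on a cell. Let $U_0\coloneqq\R^3$. For $j\ge1$, let $U_j$ be the union of the cells of $\mathcal A_{j-1}$ that meet $\{u\le2^{1-j}\}$. Then $U_j\subseteq U_{j-1}$ and
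\[
\{u\le2^{1-j}\}\subseteq U_j\subseteq\{u\le2^{3-j}\}.
\]
Put $\Sigma_j\coloneqq\mathcal A_j\cap U_j$ and $\Sigma\coloneqq\bigcup_{j\ge0}\Sigma_j$. It follows that
\begin{equation}\label{eq:fin}
\Sigma\cap\{u\ge2^{-n}\}\subseteq\Sigma_0\cup\dots\cup\Sigma_{n+3}\subseteq\mathcal A_{n+3}.
\end{equation}

Fix a line in $\R^2$. Every point of $\Sigma$ above it lies on the graph of a continuous function that is defined on the whole line and has graph in $\Sigma$. Indeed, starting in $\Sigma_j$, follow a plane of $\mathcal A_j$ inside one of the cells that make up $U_j$. If we reach the boundary of the cell, we are in $\Sigma_{j-1}$ and can repeat the procedure. Planes of $\Sigma_0$ can be followed indefinitely.

\textsc{Step 2: the map $\lambda$.} Let $\beta_0^a\coloneqq2+\ell_1$ for every $a$. For $j\ge1$, let $\beta_j^a(z)$ be the element of $\ell_a(z)+2^{-j}\Z$ in $[2^{-j},2^{1-j})$. These functions have graphs in $\Sigma$ and are continuous on segments parallel to $v_a$.

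By \eqref{eq:fin}, the set $\{u\in(0,2+\ell_1(z)]:(z,u)\in\Sigma\}$ can be listed as a strictly decreasing null sequence $\lambda(z)$. It contains all the $\beta_j^a(z)$, so $\lambda_k(z)\ge\beta_{k-1}^a(z)\ge2^{-k}$. The $n$-th entry of $\lambda(z)^r$ is some $\lambda_k(z)$ with $k\le n$. Hence \eqref{eq:fin} gives i).

\textsc{Step 3: the maps $w^a$.} Let $\sigma\coloneqq Y\cap(z+\R v_a)$. For $j\ge0$, let $\mathcal F_j$ be the set of continuous functions $h$ on $\sigma$ with graph in $\Sigma$ and $\beta_{j+1}^a\le h\le\beta_j^a$. Their graphs lie in a finite family of planes that depends only on $j$. So they are piecewise affine and $1$-Lipschitz, and both their number and their number of pieces are bounded in terms of $j$. Truncating the functions of Step 1 shows that their values at $z$ are exactly the $\lambda_k(z)$ in $[\beta_{j+1}^a(z),\beta_j^a(z)]$.

List the values at $z$ of the functions in $\mathcal F_0$, with multiplicity and in decreasing order, then those of $\mathcal F_1$, and so on. This defines $w^a(z)$. Property ii) is clear, and iii) holds because sorting preserves the Lipschitz constant.

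Only $\mathcal F_0,\dots,\mathcal F_{k-1}$ contribute to $i_k^a$, so this function is bounded. The relevant part of $\Sigma$ is a finite union of polygons, and the functions being counted are described by boundedly many real parameters. By the Tarski--Seidenberg theorem, $\lambda_k$ and $i_k^a$ are semialgebraic. This gives iv) and the measurability.
\end{proof}

For $m\in\mathcal R$ put $r_m^a(z)\coloneqq(m_{i_k^a(z)})_k\in\mathcal R$. Then
\begin{equation}\label{eq:curves}
x(z,r_m^a(z))=(z,w^a(z)^m).
\end{equation}
By Lemma \ref{lem:curves}\,iii), this map sends each segment parallel to $v_a$ isometrically into $Z$.

Fix a non-principal ultrafilter $\UU$ on $\N$. We say that a property holds for \emph{generic} $m\in\mathcal R$ if there are sets $T(m_1,\dots,m_i)\in\UU$ such that it holds whenever $m_{i+1}\in T(m_1,\dots,m_i)$ for all $i\ge0$. Any finitely many generic properties are satisfied by a common $m$.

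The next lemma uses the auxiliary game of \cite{Martin}; compare also \cite{PS}.

\begin{lemma}\label{lem:game}
Let $S\subseteq Y\times\mathcal R$ be Borel, and let $P_a(m)\coloneqq\mathcal L^2(\{z:(z,r_m^a(z))\in S\})$. Then either $\min_aP_a(m)\ge13/16$ for generic $m$, or $\max_aP_a(m)\le15/16$ for generic $m$.
\end{lemma}
\begin{proof}
Choose successively finer finite Borel partitions $\mathcal P_k$ of $Y$, with mesh tending to $0$, such that all the $i_k^a$ are constant on the atoms of $\mathcal P_k$. Discard the null atoms. Consider the tree whose nodes are the sequences $p=(C_1,r_1,\dots,C_k,r_k)$, with nested atoms $C_l\in\mathcal P_l$ and $r_l\in\N$. Write $|p|\coloneqq k$ and $C_0\coloneqq Y$. Each $(z,r)$ determines a branch. This map is Borel and injective, so we may regard $S$ as a Borel set of branches.

For a bounded function $h$ on the children of $p$, put
\[
E_ph\coloneqq\sum_{C\in\mathcal P_{k+1},\,C\subseteq C_k}\frac{\mathcal L^2(C)}{\mathcal L^2(C_k)}\lim_{n\to\UU}h(p,C,n).
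\]
Let $\eps_k\coloneqq2^{-k-6}$.

\textsc{The game.} Play starts at the root with stake $7/8$. At a node $p$ with stake $s>0$, player I chooses a $[0,1]$-valued function $h$ on the children with $E_ph\ge s$. Player II then moves to a child $q$ with $h(q)>0$, and the new stake is $h(q)$. Player I wins if the resulting branch is in $S$. By Borel determinacy for arbitrary sets of moves \cite[Theorem 20.5]{Kec}, one player has a winning strategy.

In each case we construct a set $S^*$ of branches and a $[0,1]$-valued function $g$ on the nodes such that
\begin{equation}\label{eq:super}
E_pg\le g(p)+\eps_{|p|},\qquad g=1\text{ eventually along every branch in }S^*.
\end{equation}

If I wins, let $g$ be $1$ minus the stake at the nodes that can be reached against the winning strategy, and $1$ at all other nodes. Then \eqref{eq:super} holds with $S^*$ the complement of $S$, and $g=1/8$ at the root.

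If II wins, set $g\coloneqq7/8$ at the root. Whenever $g(p)=1$, set $g\coloneqq1$ at all descendants of $p$. To each node with $g(p)<1$ we attach, inductively, a position of the game that leads to $p$, is consistent with the strategy, and has stake $s_p\le g(p)+\eps_{|p|}$. For a child $q$ of such a node, let $g(q)$ be the infimum of $h(q)$ over the legal moves $h$ that the strategy answers with $q$; set $g(q)\coloneqq1$ if there are none. If $g(q)<1$, a nearly optimal $h$ gives the position attached to $q$.

We have $E_pg\le s_p$. Otherwise $h=(g-\delta)^+$ would be legal for some $\delta>0$, and the answer $q$ would satisfy $0<h(q)<g(q)$, contradicting the definition of $g(q)$. A branch along which $g<1$ comes from a play won by II. So \eqref{eq:super} holds with $S^*=S$.

\textsc{Conclusion.} Require that
\[
g(p,C,m_i)\le\lim_{n\to\UU}g(p,C,n)+\eps_{|p|}
\]
for all nodes $p$ with $|p|<i$ and integer entries among $m_1,\dots,m_{i-1}$, and for all admissible $C$. These are finitely many conditions for each $i$, so they hold for generic $m$.

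Let $p_k(z)$ be the node of length $k$ determined by $(z,r_m^a(z))$. It is constant on the atoms of $\mathcal P_k$, and $i_{k+1}^a>k$. Hence $\int g(p_{k+1})\,\d z\le\int g(p_k)\,\d z+2\eps_k$. By Fatou's lemma, the set of $z$ whose branch lies in $S^*$ has measure at most $g({\rm root})+1/16$. This gives the two alternatives.
\end{proof}

To deal with arbitrary coordinates, we need a form of Rademacher's theorem common to the four families.

\begin{lemma}\label{lem:Rad}
Let $(f_\alpha)_{\alpha\in\N}$ be Lipschitz functions on $Z$. There are Borel maps $F_\alpha\colon Y\times\mathcal R\to\R^2$ such that, for generic $m$ and all $\alpha$ and $a$,
\[
\partial_{v_a}\big[f_\alpha(z,w^a(z)^m)\big]=F_\alpha(z,r_m^a(z))\cdot v_a\quad\text{for a.e. }z\in Y.
\]
\end{lemma}
\begin{proof}
\textsc{Step 1: the gradient.} Fix $f=f_\alpha$ and extend it to an $L$-Lipschitz function on $\R^2\times c_0$. For non-increasing $w\in c_0$ and $m_1\le\dots\le m_i$, set
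\[
f[z,w;m_1,\dots,m_i]\coloneqq\lim_{l\to\infty}\ \lim_{m_{i+1}\to\UU}\cdots\lim_{m_l\to\UU}f\big(z,w^{(m_1,\dots,m_l)}\big).
\]
The $l$-th term differs from all later ones by at most $Lw_{l+1}$. So the outer limit exists, uniformly in $m_1,\dots,m_i$.

A stretched sequence does not depend on those $m_j$ for which $w_j=w_{j+1}$. Therefore, with $k\coloneqq\#\{l:i_l^a(z)\le i\}$,
\begin{equation}\label{eq:dummy}
f[z,w^a(z);m_1,\dots,m_i]=f[z,\lambda(z);m_{i_1^a(z)},\dots,m_{i_k^a(z)}].
\end{equation}
The left-hand side is $L$-Lipschitz on segments parallel to $v_a$.

Let $Y_k$ be decreasing open sets of full measure on which the $i_l^a$ with $l\le k$ are locally constant. Put $f^{(k)}(z,r)\coloneqq f[z,\lambda(z);r_1,\dots,r_k]$. Apply \eqref{eq:dummy} for $a=1,2$, with $i=i_k^a$ and $m_j\coloneqq r_l$ for $i_{l-1}^a<j\le i_l^a$, where $i_0^a\coloneqq0$. It shows that $f^{(k)}(\cdot,r)$ is locally Lipschitz on $Y_k$, with partial derivatives bounded by $L$. Define, componentwise,
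\[
F(z,r)\coloneqq\limsup_{k\to\infty}\nabla_zf^{(k)}(z,r),
\]
where the gradient is taken to be $0$ if $z\notin Y_k$ or if it does not exist. The map $F=F_\alpha$ is Borel.

\textsc{Step 2: reduction to a.e.\ convergence.} Fix $a$ and $m\in\mathcal R$, and call $g_i(z)$ the quantity in \eqref{eq:dummy}. The functions $g_i$ converge pointwise to $f(z,w^a(z)^m)$, and they are $L$-Lipschitz in the direction $v_a$. For a.e.\ $z$ we have $\nabla g_i(z)=(\nabla_zf^{(k)})(z,r_m^a(z))$, and $k$ runs through all positive integers as $i$ grows.

Thus, if $\nabla g_i$ converges a.e., its limit is $F(z,r_m^a(z))$. The desired identity then follows by dominated convergence along segments parallel to $v_a$.

\textsc{Step 3: the choice of $m$.} Suppose that $m_1,\dots,m_i$ have been chosen. As $m_{i+1}\to\UU$, we have $g_{i+1}\to g_i$ pointwise. By Step 1 these functions are locally equi-Lipschitz on $Y_{i+1}$, so the convergence is locally uniform there. Since their gradients are uniformly bounded, $\nabla g_{i+1}\to\nabla g_i$ weakly$^*$ in $L^\infty(Y)$.

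Choose a finite partition $\mathcal Q_i$ of $Y$, refining $\mathcal Q_{i-1}$, so that the first inequality below holds. Then the second holds for all $m_{i+1}$ in some set of $\UU$:
\[
\big\|\nabla g_i-\mathbb E[\nabla g_i\,|\,\mathcal Q_i]\big\|_\infty\le2^{-i},\qquad\big\|\mathbb E[\nabla g_{i+1}-\nabla g_i\,|\,\mathcal Q_i]\big\|_\infty\le2^{-i}.
\]
At step $i$ we impose this for all $a$ and all $\alpha\le i$. Then, for generic $m$ and each $\alpha$ and $a$, the sequence $(\mathbb E[\nabla g_i\,|\,\mathcal Q_i])_{i\ge\alpha}$ is the sum of a bounded martingale and a uniformly convergent sequence. It converges a.e., and hence so does $\nabla g_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}\,{\rm b)}]
The space $Z$ is UIH by Proposition \ref{prop:Z}. Suppose that a structure $(f,G)$ computes all its curves. With $F_\alpha$ as in Lemma \ref{lem:Rad}, put
\[
V_a(z,r)\coloneqq\big(F_\alpha(z,r)\cdot v_a\big)_\alpha,\qquad S_a\coloneqq\big\{(z,r):\|V_a(z,r)\|_{G(x(z,r))}=1\big\}.
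\]
The curves given by \eqref{eq:curves} have unit speed. So, for generic $m$, we have $(z,r_m^a(z))\in S_a$ for a.e.\ $z$. This excludes the second alternative of Lemma \ref{lem:game} for each of the Borel sets $S_a$.

Consequently, for generic $m$, the set of $z$ with $(z,r_m^1(z))\in S_1\cap\dots\cap S_4$ has measure at least $1-4\cdot\frac3{16}>0$. At such a point, the vectors $V_1$, $V_2$, $V_3=V_1+V_2$ and $V_4=V_1-V_2$ all have norm $1$ in one Hilbert space. This contradicts the parallelogram rule.

To obtain a length space, fix a countable dense subset of $Z$ and join each pair $p\ne q$ of its points by a new segment of length $\|p-q\|_\infty$. The glued space $Z'$ is a complete separable length space that contains $Z$ isometrically. It is not Borel sub-Riemannian, because a structure on it would restrict to $Z$.

Sending each new segment to the straight one gives a $1$-Lipschitz map $Z'\to\R^2\times c_0$, which extends $z$ and the $u_n$. The proof of Proposition \ref{prop:Z} then applies unchanged on the set $\{(\gamma,t):\gamma_t\in Z\}$. Add one tent function per segment to the coordinates, and use $f'\otimes f'$ on the segments as in part a). This verifies Theorem \ref{thm:plan}\,c), so $Z'$ is UIH.
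\end{proof}

\end{document}
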